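\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\scalar}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\title[Hearing convex domains with the Cauchy process]{The spectrum of the Cauchy process determines generic analytic convex planar domains}
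\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R30, 35P20, 60G52, 37C83}

\begin{document}

\begin{abstract}
We consider Kac's question ``Can one hear the shape of a drum?'' for the planar Cauchy process killed outside a domain, that is, for $\sqrt{-\Delta}$ with zero exterior condition. We prove that on a residual set of analytic, strictly convex domains the eigenvalues determine the domain up to congruence. No symmetry and no closeness to a model domain is assumed. The proof rests on a trace formula. The wave trace has singularities at lengths of billiard trajectories which are perpendicular to the boundary at both ends, and at sums of two such lengths. These trajectories are closed up by jumps of the process, and the leading coefficients record the distances between their endpoints. We also prove a Poisson relation, which covers gliding rays. The boundary layer responsible for the new singularities is built from the half-line eigenfunction of Kulczycki, Kwa\'snicki, Ma{\l}ecki and St\'os.
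\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $D \subset \R^2$ be a bounded domain, and kill the isotropic Cauchy process when it leaves $D$. The generator of the killed process is $-A$, where $A$ is the operator $|\nabla| = \sqrt{-\Delta}$ restricted to functions which vanish outside $D$. Denote the eigenvalues of $A$ by $0 < \lambda_1 < \lambda_2 \le \dots$. This article is concerned with the question whether the sequence $(\lambda_j)$ determines $D$.

For Brownian motion this is the problem of Kac~\cite{kac}. The answer is negative for nonconvex polygons~\cite{gww}. Positive results for smooth domains come from the singularities of the wave trace, which lie at lengths of periodic billiard trajectories~\cite{am,gm}. They concern analytic domains with a symmetry~\cite{cdv,zel}, deformations of symmetric, nearly circular domains~\cite{dkw}, and special domains such as ellipses of small eccentricity~\cite{hz}. In particular, Zelditch~\cite{zel} proved that the spectrum is injective on a generic class of analytic domains with a mirror symmetry. As far as we know, it is an open problem whether the symmetry can be dropped.

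For the Cauchy process, the spectrum determines the area~\cite{bg} and the perimeter~\cite{bk2,fg}. Two-term asymptotics of the counting function were obtained by Ivrii~\cite{iv}, and for Dirichlet--Neumann bracketing see~\cite{kw}. These results do not depend on individual billiard trajectories. We know of no earlier description of the singularities of the wave trace of $A$ at positive times, and of no infinite-dimensional class of domains on which the spectrum of $A$ was known to be injective.

Our starting point is the work of Kulczycki, Kwa\'snicki, Ma{\l}ecki and St\'os~\cite{kkms}, which continues~\cite{bk}. They found the generalized eigenfunctions on the half-line and deduced that $\lambda_n = \frac{n \pi}{2} - \frac{\pi}{8} + O(\frac{1}{n})$ on $(-1, 1)$; see~\cite{k1,k2,zh} for later developments. In their numerical table the error of this formula alternates in sign. This suggests a contribution of a path which crosses the interval only once and returns by a jump. We show that such paths are visible in the plane, and that they determine the domain.

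Call a billiard trajectory an \emph{orthochord} if it is perpendicular to $\partial D$ at both endpoints, its \emph{feet}. For a cutoff function $\ph$ concentrated near a time $T > 0$, let
\begin{equation}
\label{eq:W}
 W_\ph(k) = \sum_{j} \int_0^\infty \frac{\ph(t)}{t} \, e^{i t (k - \lambda_j)} dt .
\end{equation}
The first part of the article (Sections~\ref{sec:prop}--\ref{sec:trace}) gives the asymptotics of $W_\ph(k)$ as $k \to \infty$ for a generic smooth, strictly convex domain. If $T$ is the length of a primitive orthochord $\gamma$ with feet $x, y$, then
\begin{equation}
\label{eq:one}
 W_\ph(k) \sim \frac{2 b_\gamma}{|x - y|^3} \, k^{-5/2} e^{i k T}
\end{equation}
with $b_\gamma \ne 0$. If $T$ is the sum of the lengths of two different primitive orthochords $\gamma$, $\gamma'$, with feet $x, y$ and $x', y'$, then
\begin{equation}
\label{eq:two}
 W_\ph(k) \sim 2 b_\gamma b_{\gamma'} \left( \frac{1}{|x - x'|^3 |y - y'|^3} + \frac{1}{|x - y'|^3 |y - x'|^3} \right) k^{-5} e^{i k T} ;
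\end{equation}
see Theorem~\ref{th:trace}. The wave trace of the Laplacian is smooth at these times.

In the second part (Section~\ref{sec:inv} and the appendices) we solve the inverse problem. The constants $b_\gamma$ cancel between~\eqref{eq:one} and~\eqref{eq:two}, so a function of the four feet is a spectral invariant. There are infinitely many feet, and we recover their positions from these invariants. The outcome is our main result, Theorem~\ref{th:main}:
\begin{quote}
\emph{Two analytic, strictly convex planar domains in general position are congruent if the killed Cauchy process has the same eigenvalues in both.}
\end{quote}
General position is defined in Section~\ref{sec:pre}. It holds for a residual set of analytic domains, see Proposition~\ref{prop:generic}.

Several tools are adapted from the local theory. Propagation at the boundary is studied with operators generated by tangent vector fields, following Melrose and Sj\"ostrand~\cite{ms} and Vasy~\cite{va}, and with exponential weights as in~\cite{ct}. Oblique reflection uses the Wiener--Hopf factorization, as in~\cite{es,k1}. The genericity argument is of the kind developed by Petkov and Stoyanov~\cite{ps}, and algebraic independence is used as in the rigidity theory of frameworks~\cite{co}.

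\section{Notation and preliminaries}
\label{sec:pre}

\noindent
Throughout, $D$ is an \emph{oval}: a bounded convex planar domain with $C^\infty$ boundary of positive curvature $\kappa$. Functions on $D$ are extended by zero. The $L^2(D)$ norm and the operator norm are denoted by $\norm{\cdot}$. Off the diagonal, the kernel of $|\nabla|$ is $-\frac{1}{2\pi} |x - y|^{-3}$.

Let $\tilde{H}^\sigma$ consist of the elements of $H^\sigma(\R^2)$ supported in $\overline{D}$. For $0 \le \sigma < \frac12$ this space coincides with $H^\sigma(D)$. The operator $A$ is defined by the form $\scalar{|\nabla| u, u}$ on $\tilde{H}^{1/2}$. We have $\lambda_j \ge c \sqrt{j}$ by~\cite{bg}. By the regularity theory of~\cite{es,gr}, every $u$ in the domain of $A$ satisfies
\begin{equation}
\label{eq:reg}
 \norm{u}_{H^{3/4}(\R^2)} \le C \norm{A u}_{H^{-1/4}(D)} .
\end{equation}

The following facts about dimension one are proved in~\cite{kkms}. There is a continuous function $\psi$, equal to zero on $(-\infty, 0]$, such that $|\nabla| \psi = \psi$ and $\psi(x) = \sin(x + \frac{\pi}{8}) - \varrho(x)$ on $(0, \infty)$. Here $\varrho'(x) = O(x^{-1/2})$, $\varrho^{(n)}(x) = O(x^{-n-2})$ for $n \ge 0$, and $\int_0^\infty \varrho = \cos \frac{\pi}{8} - \frac{\sqrt2}{2}$. Put $Y(x) = \sqrt{2} \, (i \psi(x) - \int_0^x \psi)$. Then $Y$ vanishes on $(-\infty, 0]$, and for $x > 0$
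\begin{equation}
\label{eq:Y}
 Y(x) = -1 + \sqrt2 \, e^{i (x + \pi/8)} - \sqrt2 \Bigl( i \varrho(x) + \int_x^\infty \varrho \Bigr) , \qquad (|\nabla| - 1) Y(x) = 1 .
\end{equation}
Indeed, $(|\nabla| - 1) Y$ has zero derivative on $(0, \infty)$, and it tends to $1$ at infinity.

Near $\partial D$ we use the signed distance $r$ to the boundary, positive in $D$, and the arc length $s$ of the nearest boundary point. The dual variables are $\zeta$ and $\eta$, so that $|\xi|^2 = \zeta^2 + \eta^2 (1 - \kappa r)^{-2}$. Let $\Sigma$ be the set $\overline{D} \times \{|\xi| = 1\}$ in which $(\zeta, \eta)$ and $(-\zeta, \eta)$ are identified over $\partial D$. Near the boundary it is embedded by the coordinates $(r, s, \tau, \eta)$, where $\tau = r \zeta$. The \emph{flow} on $\Sigma$ is the billiard motion with unit speed, except that points with $r = 0$, $\eta = \pm 1$ glide along $\partial D$. Near these points
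\begin{equation}
\label{eq:glide}
 r = O(1 - |\eta|) , \qquad \dot{\eta} = O(1 - |\eta|) , \qquad \dot{s} = \sign \eta + O(1 - |\eta|) .
\end{equation}
Hence the flow is continuous. The set $\cP \subset (0, \infty)$ of its periods is therefore relatively closed. It consists of the lengths of periodic billiard trajectories and the multiples of the perimeter.

Orthochords with $n$ segments are the critical points of
\[
 L_n(x_0, \dots, x_n) = \sum_{i=1}^n |x_i - x_{i-1}| , \qquad x_i \in \partial D, \quad x_i \ne x_{i-1} .
\]
An orthochord is \emph{nondegenerate} if the Hessian of $L_n$ is invertible. Equivalently, for trajectories launched normally near $x_0$, the value of $\eta$ at the $n$-th hit has nonzero derivative with respect to the starting point. An orthochord is \emph{primitive} if none of its intermediate reflections is perpendicular. Every orthochord runs back and forth along a primitive one, and we identify a primitive orthochord with its reverse.

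Each foot, and each segment, belongs to only one primitive orthochord. The two feet of a primitive orthochord are different: otherwise it would coincide with its reverse and have a perpendicular reflection in the middle. We write $\ell_\gamma$ for the length of $\gamma$, and $\cO$ for the set of finite nonempty sums of lengths of orthochords.

A \emph{vertex} is a reflection point of a periodic billiard trajectory. This includes all reflection points and feet of orthochords. We say that $D$ is \emph{in general position} if the following numbers are algebraically independent over $\Q$: the perimeter of $D$ and, for every vertex, its two coordinates and the curvature at it.

\begin{lemma}
\label{lem:gp}
Let $D$ be in general position.
\begin{enumerate}
\item[(a)] The perimeter, the lengths of primitive orthochords, and the lengths of prime periodic trajectories with no perpendicular reflection (taken up to reversal) are linearly independent over $\Q$.
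\item[(b)] All orthochords are nondegenerate, and only finitely many have length below any given bound.
\end{enumerate}
\end{lemma}

\begin{proof}
The trajectories listed in (a) have no common segments. A linear relation would thus have the form $n_0 |\partial D| = \sum n_{ab} |y_a - y_b|$, with distinct vertices $y_a$ and not all coefficients zero. No function $n_0 P - \sum \pm n_{ab} |y_a - y_b|$ of the free variables $P$, $y_a$ vanishes identically, as its singularities at $y_a = y_b$ show. The product over all signs is therefore a nonzero rational polynomial, and it would vanish at our data.

The $i$-th diagonal entry of the Hessian of $L_n$ contains a term $-c_i \kappa(x_i)$ with $c_i > 0$. The numbers $c_i$ and all other terms of the Hessian are algebraic over the field generated by the coordinates of the vertices, because the normals are bisectors. So the determinant is a nonzero polynomial in the curvatures with such coefficients, and it cannot vanish. Finally, the pairs (foot, length) with bounded length form a compact set, which is discrete by nondegeneracy.
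\end{proof}

We write $h = 1/k$, and $O(h^\infty)$ means $O(h^N)$ for every $N$. We use the standard calculus of semiclassical pseudodifferential operators, its functional calculus and semiclassical measures~\cite{ds,zw}, and the WKB construction of Lagrangian solutions~\cite{du}.

\section{Propagation of singularities}
\label{sec:prop}

\noindent
We first remove the long jumps. Fix a small $\eps > 0$ and let $R = h^{-\eps}$. Let $m_1$ be a smooth, positive, radial, convex function equal to $|\xi|$ for $|\xi| \ge 1$, and put $m(\xi) = R \, m_1(\xi / R)$. Then $m \ge |\xi|$ and $|\nabla m| \le 1$. Define $A_0$ in the same way as $A$, with the multiplier $m$ in place of $|\xi|$, and let
\[
 K = A - A_0 , \qquad U(t) = e^{-i t A_0} , \qquad H = h A_0 , \qquad G = (1 + H)^{-1} .
\]
By $\Pi$ we denote any operator $\chi(h^{-1/2} (G - \frac12))$ with real $\chi \in C_c^\infty(\R)$ equal to $1$ near $0$. It localizes to $|A_0 - k| \lesssim h^{-1/2}$. Choose a real $g_0 \in C_c^\infty(\R)$ with $g_0(y) = y^{-1} - 1$ near $y = \frac12$, and let $A_1 = h^{-1} g_0(G)$. This operator is bounded, and $U(t) \Pi = e^{-i t A_1} \Pi$ for small $h$. We show that $U(t) \Pi$ follows the flow up to $O(h^\infty)$.

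We use \emph{charts} of two kinds. The first is a collar $\{0 < r < r_0\}$ with the vector fields $X_1 = b(r) \partial_r$ and $X_2 = \partial_s$. Here $b(r) = r$ for $r \le r_0 / 2$, $b > 0$ on $(0, r_0)$, and $b = 0$ for $r \ge r_0$. The second is a round annulus with closure in $D$, with the same fields in polar coordinates and with $b$ positive exactly in the annulus. In both cases we extend $X_1, X_2$ to smooth compactly supported fields on $\R^2$ which commute in $D$. They are tangent to $\partial D$. We identify $X_j$ with the skew-adjoint operator $X_j + \frac12 \operatorname{div} X_j$, and we write $\tau = X_1 \cdot \xi$, $\eta = X_2 \cdot \xi$.

A \emph{symbol} is a real, smooth function $F(x, \tau, \eta)$ with compact support in a chart. In the collar it is smooth up to $r = 0$ and supported in $0 \le r < r_0/2$. Write $F = \int f_\sigma(x) e^{i (\sigma_1 \tau + \sigma_2 \eta)} d\sigma$, and let $\Op F$ be the self-adjoint part of
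\begin{equation}
\label{eq:Op}
 \int_{\R^2} f_\sigma(x) \, e^{h \sigma \cdot X} d\sigma .
\end{equation}
In the variables $(\int dr / b, s)$ this is the ordinary semiclassical calculus on a cylinder, for symbols with bounded derivatives. Away from $\partial D$ it agrees with the usual calculus on $\R^2$. Occasionally we add to $F$ a smooth function of $x$ supported in the chart, which acts by multiplication, and speak of an \emph{extended symbol}.

Fix a chart. Let $\cC$ be the class of $h$-dependent operators on $L^2(D)$ whose $j$-fold commutators with $h X_1$, $h X_2$ and functions $f \in C^\infty(\overline{D})$ are $O(h^{\eps j})$ for all $j \ge 0$, uniformly for $f$ in bounded sets. This is an algebra.

\begin{lemma}
\label{lem:comm}
For every extended symbol $F$, the operators $\Op F$, $G$, $\Pi$ belong to $\cC$, and
\[
 [\Op F, \cC] \subset h^\eps \cC , \qquad [\Op F, G] \in h \cC , \qquad [\Op F, A_1] \in \cC .
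\]
Moreover, if $Z = (x_1, x_2, -i h X_1, -i h X_2)$, then
\begin{equation}
\label{eq:chain}
 [G, \Op F] = \sum_{a = 1}^4 \Op(\partial_a F) \, [G, Z_a] + O(h^{1 + \eps}) .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\partial^\alpha m| \le C_\alpha (R + |\xi|)^{1 - |\alpha|}$. An iterated commutator of this multiplier with $i$ functions and any number of vector fields therefore has a symbol of size $(R + |\xi|)^{1 - i}$. Functions and the flows of $X_j$ preserve $\tilde{H}^{1/2}$. Give this space the norm $\norm{(1 + H)^{1/2} u}$. Then a $j$-fold commutator of $H$ with functions and with $h X_1, h X_2$ is $O(h^{1 + \eps (j - 1)})$ as a map from $\tilde{H}^{1/2}$ to its dual.

From $[Z, G] = -G [Z, H] G$ we get $[f, G], [h X_j, G] \in h \cC$. By Duhamel's formula the same is true for $e^{i \sigma G}$, and $e^{i \sigma h^{-1/2} G} \in \cC$, with bounds polynomial in $\sigma$. Fourier inversion gives $[f, A_1], [h X_j, A_1] \in \cC$ and $\Pi \in \cC$.

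The unitary operator $e^{h \sigma \cdot X}$ commutes with $X_1, X_2$. Its commutator with $f$ is $e^{h \sigma \cdot X}$ multiplied by a function which is $O(h |\sigma|)$ together with its $X$-derivatives. So $e^{h \sigma \cdot X} \in \cC$ with polynomial bounds. The remaining inclusions follow from~\eqref{eq:Op} and
\[
 [f e^{h \sigma \cdot X}, C] = [f, C] e^{h \sigma \cdot X} + f \int_0^1 e^{t h \sigma \cdot X} [h \sigma \cdot X, C] e^{(1 - t) h \sigma \cdot X} dt .
\]
For $C = G$ the factors may be reordered with an error $O(h^{1 + \eps})$. With the same error, $[f, G] = \sum_j \partial_j f \, [x_j, G]$ by the symbolic calculus. This gives~\eqref{eq:chain}.
\end{proof}

Elements of $\cC$ are pseudolocal: if the extended symbol $F'$ equals $1$ near $\supp F$, then
\begin{equation}
\label{eq:pseudo}
 (1 - \Op F') \, C \Op F = O(h^\infty) , \qquad C \in \cC .
\end{equation}
To see this, insert a symbol between $F$ and $F'$, with quantization $B$. Modulo $O(h^\infty)$ one may replace $C$ in~\eqref{eq:pseudo} by $\pm \ad_B^j C = O(h^{\eps j})$.

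At an interior point of $\Sigma$, the only \emph{admissible velocity} is that of the flow. At a boundary point we call $V = (\dot{r}, \dot{s}, \dot{\tau}, \dot{\eta})$ admissible if
\begin{equation}
\label{eq:adm}
 |\dot{r}| \le 1 , \qquad |\dot{s} - \eta| \le 1 - |\eta| , \qquad 1 - |\eta| \le \dot{\tau} \le 1 , \qquad \dot{\eta} = 0 .
\end{equation}

\begin{lemma}
\label{lem:vel}
Suppose that $\norm{v} = 1$ and $\norm{(G - \frac12) v} \to 0$ along a sequence $h \to 0$.
\begin{enumerate}
\item[(a)] If an extended symbol $F$ vanishes on $\Sigma$, then $\norm{(\Op F) v} \to 0$.
\item[(b)] If symbols $F_0, F$ satisfy $F_0 + dF(V) \le 0$ on $\Sigma$ for all admissible $V$, then
\[
 \limsup \, \scalar{(\Op F_0 + i [A_1, \Op F]) v, v} \le 0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:reg} and interpolation between $H^{-1/2}(D)$ and $L^2(D)$, we have $\norm{G u}_{H^{3/4}} \le C h^{-3/4} \norm{u}$. Let $y = 2 G v$. Then $y - v \to 0$ and $(H - 1) y \to 0$. After passing to a subsequence, $y$ has a semiclassical measure $\nu$ on $\overline{D} \times \R^2$. By the $H^{3/4}$ bound it is a probability measure, and it may be tested with symbols growing like $|\xi|$.

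On functions with frequencies $O(1/h)$, the operator $e^{h \sigma \cdot X}$ acts up to $o(1)$ as the usual quantization of $e^{i \sigma \cdot (\tau, \eta)}$. Hence $\scalar{(\Op F) v, v} \to \int F d\nu$. For a symbol $F'$, the function $y' = 2 G (\Op F') v$ obeys the same $H^{3/4}$ bound, and $y' - (\Op F') y \to 0$. Therefore
\[
 0 = \lim \scalar{(H - 1) y, y'} = \int (|\xi| - 1) F' d\nu .
\]
Thus the conditional mean of $|\xi|$ given $z = (x, \tau, \eta)$ equals $1$. In the interior $z$ determines $\xi$, so $|\xi| = 1$. On the boundary we get $|\eta| \le 1$. So $z \in \Sigma$ almost surely, which proves (a).

Duhamel's formula and $g_0'(\frac12) = -4$ give $\scalar{[A_1, \Op F] v, v} = -4 h^{-1} \scalar{[G, \Op F] v, v} + o(1)$. By~\eqref{eq:chain},
\[
 \scalar{i [A_1, \Op F] v, v} = \sum_a \scalar{i h^{-1} [H, Z_a] y, \, 2 G \Op(\partial_a F) v} + o(1) .
\]
For $Z_a = -i h X_j$ the term tends to $\int \{|\xi|, X_j \cdot \xi\} \, \partial_a F d\nu$. The Poisson bracket here is continuous at $\xi = 0$. For $Z_a = x_a$ the operator $i h^{-1} [H, x_a]$ is the multiplier $\partial_a m$, which commutes with smooth functions up to $O(1/R)$. Since $|\nabla m| \le 1$, along a subsequence the term tends to $\int \omega_a \partial_a F d\nu$, where $|\omega| \le 1$ and $\omega = \xi / |\xi|$ for $\xi \ne 0$.

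The sum thus tends to $\int dF(V) d\nu$, where $V(z)$ is the conditional mean of $(\omega, \{|\xi|, \tau\}, \{|\xi|, \eta\})$. In the interior this is the velocity of the flow. At $r = 0$ we have $\{|\xi|, \eta\} = 0$, and $\{|\xi|, \tau\} = \zeta^2 / |\xi|$ lies between $|\xi| - |\eta|$ and $|\xi|$. If $\eta \ne 0$, then $\dot{s}$ is the conditional mean of $\eta / |\xi|$, which lies between $\eta$ and $\sign \eta$ by Jensen's inequality. So~\eqref{eq:adm} holds, and (b) follows.
\end{proof}

Part (a) improves itself: if an extended symbol $F$ vanishes near $\Sigma$, then
\begin{equation}
\label{eq:ell}
 (\Op F) \Pi = O(h^\infty) .
\end{equation}
Indeed, let $B = \Op F$ and $B' = \Op F'$, where $F' = 1$ near $\supp F$ and $F' = 0$ near $\Sigma$. Choose $\Pi'$ with $\Pi' \Pi = \Pi$. By~\eqref{eq:pseudo}, $B \Pi = B' \Pi' B \Pi + B' [B, \Pi'] B' \Pi + O(h^\infty)$. Since $\norm{B' \Pi'} \to 0$, we get $\norm{B \Pi} \le C h^\eps \norm{B' \Pi} + O(h^\infty)$, and this can be iterated. In particular,
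\begin{equation}
\label{eq:part}
 \Pi = \sum_j (\Op F_j) \Pi + O(h^\infty) = \sum_j \Pi \Op F_j + O(h^\infty)
\end{equation}
for a finite family of symbols with arbitrarily small supports.

\begin{lemma}
\label{lem:weight}
Let $u(t) = U(t) \Pi u_0$ with $\norm{u_0} \le 1$. Let $\Phi_t$, $t_0 \le t \le t_1$, be a smooth family of symbols in one chart, such that $\partial_t \Phi_t + d\Phi_t(V) \le 0$ on $\Sigma$ for all admissible $V$. Suppose that $(\Op \Phi_{t_0}) u(t_0) = O(h^\infty)$. Then for each symbol $F$ and $c > 0$ we have $(\Op F) u(t) = O(h^\infty)$, uniformly over those $t$ for which $\Phi_t \ge 2 c$ on $\supp F$.
\end{lemma}

\begin{proof}
Fix $M$, and let $\mu = M \log \frac1h$, $B = \Op \Phi_t$, $v = e^{\mu B} u(t)$. The operators $e^{\pm \mu B}$ are polynomially bounded in $1/h$, so $\norm{v(t_0)} \le C$. Taylor's formula of high order and Lemma~\ref{lem:comm} give
\[
 e^{\mu B} A_1 e^{-\mu B} = A_1 + \mu [B, A_1] + o(1) , \quad (\partial_t e^{\mu B}) e^{-\mu B} = \mu \, \partial_t B + o(1) , \quad e^{\mu B} G e^{-\mu B} = G + o(1) .
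\]
By the first two formulas,
\[
 \tfrac12 \partial_t \norm{v}^2 = \mu \scalar{(\partial_t B + i [A_1, B]) v, v} + o(1) \norm{v}^2 .
\]
For large $N$ we have $e^{\mu B} (G - \frac12)^N u(t) = o(1)$. The third formula then shows that $\norm{(G - \frac12)^N v} = o(\norm{v})$, and hence $\norm{(G - \frac12) v} = o(\norm{v})$, whenever $\norm{v} \ge 1$. At such times $\partial_t \norm{v}^2 \le o(\mu) \norm{v}^2$ by Lemma~\ref{lem:vel}(b), uniformly in $t$ by compactness. Therefore $\norm{v(t)} \le h^{-1}$ for small $h$.

It follows that $\norm{\ind_{[c, \infty)}(B) u(t)} \le h^{M c - 1}$, where $M$ is arbitrary. Finally, $(\Op F) \ind_{(-\infty, c)}(B) = O(h^\infty)$ by the functional calculus on the cylinder.
\end{proof}

\begin{proposition}
\label{prop:prop}
Let $F, F'$ be symbols and let $I \subset \R$ be compact. If the flow takes no point of $\Sigma \cap \supp F$ into $\supp F'$ at a time $t \in I$, then $(\Op F') U(t) \Pi \Op F = O(h^\infty)$ uniformly in $t \in I$.
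\end{proposition}

\begin{proof}
By taking adjoints we may assume that $t \ge 0$. Let $u(t) = U(t) \Pi (\Op F) u_0$ for an arbitrary family of unit vectors $u_0$. Say that $u(t)$ is negligible at $z$ if $(\Op F_1) u(t) = O(h^\infty)$ for all $F_1$ supported near $z$. This holds off $\Sigma$ by~\eqref{eq:ell}, and for $t = 0$ off $\supp F$ by~\eqref{eq:pseudo}. By compactness it suffices to show that this property is carried along each trajectory $z(t)$, locally uniformly in $t$. We use Lemma~\ref{lem:weight} with three families $\Phi_t$. Cutoffs in the remaining variables are understood; they can be taken constant near the relevant part of $\Sigma$.

\emph{Interior points.} Transport a bump function by the free motion.

\emph{Reflections.} Let $z(t_1) = (0, s_1, 0, \eta_1)$ with $|\eta_1| < 1$. Near this point of $\Sigma$, $r$ is comparable with $|\tau|$, and admissible velocities satisfy $\dot{\tau} \ge c > 0$ and $|V| \le C$. Let $\chi$ be smooth, nonincreasing, nonnegative, and positive exactly on $(-\infty, c \delta / 2)$. With $t' = t_1 - t$, put
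\[
 \Phi_t = \chi(\tau + c t') \, \chi(-\tau - C t') \prod_\pm \chi(\pm (s - s_1) - C t') \, \chi(\pm (\eta - \eta_1) - C t') .
\]
Every argument of $\chi$ is nondecreasing along admissible velocities, and $\Phi_t(z(t)) > 0$ for $t$ near $t_1$. On $\Sigma$, the support of $\Phi_{t_1 - \delta}$ consists of interior points with $\tau < 0$. For small $\delta$ they lie on incoming lines close to that of $z(t)$, so $u(t_1 - \delta)$ is negligible there by the previous case. If the trajectory starts on the boundary, use the same family from $t = t_1 = 0$ on.

\emph{Gliding.} Let $z(t) = (0, s_0 + t, 0, 1)$; the case $\eta = -1$ is symmetric. Admissible velocities satisfy~\eqref{eq:glide}. Hence for large $C$ the function $e^{C t} ((s - s_0 - t)^2 + 1 - \eta)$ is nondecreasing along them, on $\Sigma$ near $z(t)$. Compose it with $\chi$.
\end{proof}

A family $u$, bounded in $L^2(D)$, is \emph{carried} by a closed set $S \subset \Sigma$ if it is negligible at every point of $\Sigma \setminus S$. Let
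\[
 \Lambda_\ph = \int_0^\infty \ph(t) e^{i k t} U(t) dt .
\]
For $\ph \in C_c^\infty(0, \infty)$ we have $\Lambda_\ph (1 - \Pi) = O(h^\infty)$. So~\eqref{eq:part} and Proposition~\ref{prop:prop} give
\begin{equation}
\label{eq:neg}
 \scalar{\Lambda_\ph u, v} = O(h^\infty)
\end{equation}
if $u, v$ are carried by $S, S'$ and the flow takes no point of $S$ to $S'$ at a time in $\supp \ph$. This remains true, uniformly, for $\ph(t) e^{i \sigma t}$ with $|\sigma| \le R$.

If $f \in C^\infty(\overline{D})$ has $j$-th derivatives $O(R^j)$, then $(h X)^\alpha f = O((h R)^{|\alpha|})$. Hence $f$ is carried by the points of $\Sigma$ over $\supp f$ with $\tau = \eta = 0$. These are the normal directions at boundary points. For two such functions, only orthochords contribute to $\scalar{\Lambda_\ph f, g}$.

\section{The contribution of an orthochord}
\label{sec:chord}

\noindent
We now compute this contribution. In this section $\norm{f}_*$ is a $C^{N_0}(\overline{D})$ norm, where $N_0$ is large, may depend on the orthochord, and does not depend on $\eps$. All constructions are linear in $f$. Whenever an $O(h^\infty)$ term is discarded, a bound $O(h^4)$ is enough, and this needs a number of derivatives of $f$ which is independent of $\eps$.

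\begin{lemma}
\label{lem:emit}
Let $f \in C^\infty(\overline{D})$, and let $\chi(r)$ be a cutoff supported in a thin collar and equal to $1$ near $r = 0$. Put
\[
 w_0 = \sqrt2 \, h \, e^{i (k r + \pi/8)} f(0, s) (1 - \kappa r)^{-1/2} .
\]
There is $u$ in the domain of $A$ such that $\norm{u} \le C h \norm{f}_*$ and
\[
 (A_0 - k) u = f - i \chi' w_0 + e , \qquad \norm{e}_{H^1(D)} \le C h R^2 \norm{f}_* .
\]
On compact subsets of $D$ we have $u - \chi w_0 = O(h) \norm{f}_*$ in $H^1$. The function $u$ is carried by the inward normal rays which start in $\supp f \cap \partial D$, within $\supp \chi$.
\end{lemma}

\begin{proof}
For smooth $a$ supported in a two-sided collar, the symbolic calculus gives
\[
 |\nabla| (a e^{i \sigma r}) = e^{i \sigma r} \bigl( |\sigma| a - i (\sign \sigma) (\partial_r a + \tfrac12 a \Delta r) + O((1 + |\sigma|)^{-1}) \bigr) .
\]
The same bound holds for $x$-derivatives of the remainder, and away from $\supp a$ the left side decays rapidly in $\sigma$. By Fourier inversion, for a function $q$ of one variable,
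\begin{equation}
\label{eq:conormal}
 |\nabla| (a \, q(r)) = a \, (|\nabla| q)(r) - i (\partial_r a + \tfrac12 a \Delta r) (J q)(r) + O_{H^1(D)}(\norm{q}_{L^2(\R)}) ,
\end{equation}
where $J$ is the multiplier $\sign \sigma$.

Let $a_0 = \chi(r) f(0, s) (1 - \kappa r)^{-1/2}$. Since $\Delta r = -\kappa / (1 - \kappa r)$, we have $\partial_r a_0 + \frac12 a_0 \Delta r = \chi' f(0, s) (1 - \kappa r)^{-1/2}$. Write $f = a_0 + r a_1 + f_2$, where $a_1$ is $\chi(r)$ times a function of $s$, and $f_2 = O(r^2)$. Put $Y_0(r) = h Y(k r)$, $Y_1(r) = \int_0^r Y_0$, and
\[
 u = a_0 Y_0(r) + a_1 Y_1(r) - h f_2 \in \tilde{H}^{1/2} .
\]
We apply~\eqref{eq:conormal} to $q_j = \chi_1 Y_j$, where $\chi_1$ is a cutoff equal to $1$ near $\supp \chi$. The formulas below are meant for $r > 0$ in $\supp \chi$.

By~\eqref{eq:Y}, $\norm{q_0}_{L^2} = O(h)$ and $(|\nabla| - k) q_0 = 1 + O_{C^1}(h)$. On $\supp \chi'$ we have $J q_0 = \sqrt2 \, h e^{i (k r + \pi/8)} + O_{C^1}(h)$. So the first term of $u$ contributes $a_0 - i \chi' w_0 + O_{H^1}(h)$ to $(|\nabla| - k) u$.

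Next, $\norm{q_1}_{H^1} = O(h)$, and the derivative of $(|\nabla| - k) q_1$ is $1 + O(h)$. Since $Y_1 = -h r + O(h^2 \log k)$, evaluation at a fixed $r > 0$ shows that $(|\nabla| - k) q_1 = r + O_{C^1}(h \log k)$. So the second term contributes $r a_1 + O_{H^1}(h \log k)$.

The third term contributes $f_2 + O_{H^1}(h)$, because $f_2 \in H^2(\R^2)$. Finally, the passage from $A$ to $A_0$ is covered by
\begin{equation}
\label{eq:K}
 \norm{K u}_{H^1(D)} \le C R^2 \norm{u} .
\end{equation}
The last two assertions follow from~\eqref{eq:Y} and from $\norm{X_2^j u} = O(h)$ for all $j$.
\end{proof}

We measure errors in the norm $N(f) = \norm{(A_0 - k - i)^{-1} f}$. For $\ph \in C_c^\infty(0, \infty)$,
\begin{equation}
\label{eq:NN}
 |\scalar{\Lambda_\ph f, g}| \le C N(f) N(g) .
\end{equation}
Interpolation between $L^2(D)$ and the form domain gives
\begin{equation}
\label{eq:frac}
 \norm{(1 + A_0)^\sigma f} \le C R^\sigma \norm{f}_{H^\sigma(D)} , \qquad 0 \le \sigma < \tfrac12 .
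\end{equation}

\begin{lemma}
\label{lem:N}
There is $c > 0$ such that for all sufficiently small $\eps$,
\[
 N(f) \le C h \norm{f}_* , \qquad N(f) \le C h^{1/2 + c} \norm{f}_{H^1(D)} .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:frac}, $N(f) \le C (h R)^\sigma \norm{f}_{H^\sigma(D)}$ for $\sigma < \frac12$. Lemma~\ref{lem:emit} then gives $N(f) \le \norm{u} + \norm{\chi' w_0} + N(e) \le C h \norm{f}_*$. In particular $N(f) \le C h \norm{f}_{H^n(D)}$ for a fixed $n$. Interpolate at $H^1$ between $H^\sigma$ and $H^n$. As $\sigma \to \frac12$ and $\eps \to 0$, the resulting power of $h$ tends to $\frac12 + \frac{1}{4 n - 2}$.
\end{proof}

By a \emph{beam} we mean a Lagrangian solution $w$ of $(|\nabla| - k) w = O(h^\infty)$, defined microlocally along a segment and associated with a thin one-parameter family of oriented lines. Beams ignore the boundary and are continued slightly beyond it. They are normalized so that $w$ and its semiclassical derivatives are $O(h)$ in $L^2$. The same bound holds for their traces on curves transversal to the lines, and such a trace may be prescribed. The principal symbol is transported along the lines, also through caustics.

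\begin{lemma}
\label{lem:refl}
Let a sufficiently thin beam $w_-$ reach $\partial D$ near a point $p$ with $0 < |\eta| < 1$. Let $\chi$ be a cutoff near $p$, equal to $1$ near the set where the lines of $w_-$ meet $\partial D$. There are a beam $w_+$ along the reflected lines and a function $u$ in the domain of $A$ with the following properties. On $\partial D$ the principal symbols of $w_\pm$ differ by a factor of modulus one. With $w = \chi (w_- + w_+)$, we have $\norm{u} = O(h)$, $u = w + O(h^\infty)$ on compact subsets of $D$, and
\[
 (A - k) u = (|\nabla| - k) w + e \quad \text{in } D , \qquad N(e) = o(h^{3/2}) .
\]
The function $u$ is carried by the broken rays near $p$.
\end{lemma}

\begin{proof}
We use the coordinates $(r, s)$ and the left semiclassical quantization $\operatorname{op}$. Let $\beta(r, s, \eta)$ equal $|\eta| / (1 - \kappa r)$ near the values taken on the beam at $p$. Extend it so that it lies between positive constants and has bounded derivatives. We factorize
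\[
 \sqrt{\zeta^2 + \beta^2} + 1 = E \overline{E} ,
\]
where $E$ is holomorphic and nonzero in $\imag \zeta < 0$. Explicitly, $E = (\beta + i \zeta)^{1/2} e^{l}$, where $l$ is the Cauchy projection of $\log(1 + (\zeta^2 + \beta^2)^{-1/2})$ onto functions holomorphic in the lower half-plane. Thus $E$ is an elliptic symbol in $S(\scalar{\zeta}^{1/2})$. By the Paley--Wiener theorem, $\operatorname{op}(E)$ preserves support in $\{r \ge 0\}$, and $\operatorname{op}(1 / \overline{E})$ preserves support in $\{r \le 0\}$.

Consider functions localized in $(r, s, \eta)$ near the beam at $p$. There $\xi \ne 0$, so $h |\nabla|$ acts on them with a smooth symbol $\sqrt{\zeta^2 + \beta^2} + O(h)$, whose derivatives are bounded. The composition formula gives, on such functions,
\begin{equation}
\label{eq:WH}
 (h |\nabla| - 1) \operatorname{op}(E) = \operatorname{op}(1 / \overline{E}) (-h^2 \Delta - 1) + h Q , \qquad Q \in \operatorname{op} S(\scalar{\zeta}^{1/2}) .
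\end{equation}

Let $\tilde{w} = \operatorname{op}(E)^{-1} w$. By ellipticity, the trace of $w_+$ can be chosen, order by order, so that $\tilde{w} = O(h^\infty)$ on $r = 0$. The ratio of the principal symbols is $-E(\zeta) / E(-\zeta)$ with $\zeta = \sqrt{1 - \eta^2}$, which has modulus one. After an $O(h^\infty)$ change, $\tilde{w}$ vanishes on $r = 0$. Then $\ind_{r > 0} \tilde{w} \in H^1$, and we define
\[
 u = \operatorname{op}(E) (\ind_{r > 0} \tilde{w}) = w - \operatorname{op}(E) (\ind_{r < 0} \tilde{w}) + O(h^\infty) ,
\]
cut off to the coordinate patch. The first expression shows that $u \in \tilde{H}^{1/2}$. Apply~\eqref{eq:WH} to $\ind_{r < 0} \tilde{w}$. The first term on its right side vanishes in $r > 0$. So the required equation holds with $e = -Q(\ind_{r < 0} \tilde{w})$, up to an error $O(h^\infty)$ in the dual of $\tilde{H}^{1/2}$. Subtracting $A^{-1}$ of this error puts $u$ in the domain of $A$ and changes $u$ and $e$ by $O(h^\infty)$.

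Split $\ind_{r < 0} \tilde{w}$ smoothly into slabs of width $h$. Each piece has semiclassical $H^1$ norm $O(h^{3/2})$. Because the symbol of $Q$ is smooth in $\zeta$, the $n$-th slab contributes $O(n^{-N} h^{3/2})$ to $\norm{e}$. Hence $\norm{e} = O(h^{3/2})$, and $e$ and $u - w$ are $O(h^\infty)$ on compact subsets of $D$. Both $u$ and $e$ retain the localization in $(s, \eta)$. In particular, $e$ is carried by the reflection points.

The flow leaves these points at once. By Proposition~\ref{prop:prop}, $\scalar{U(t) \Pi e, \Pi e} = O(h^\infty)$ for each $t$ with $0 < |t| \le \delta$, if $\delta$ is small. There is a bounded function $\rho$ supported in $[-\delta, \delta]$ with $\hat{\rho}(\lambda) \ge (1 + \lambda^2)^{-1}$: take a multiple of $e^{-|t|}$ times a positive definite bump. Therefore
\[
 N(e)^2 \le C \int_{-\delta}^\delta |\scalar{U(t) \Pi e, \Pi e}| \, dt + C h \norm{e}^2 = o(h^3)
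\]
by dominated convergence.
\end{proof}

\begin{proposition}
\label{prop:pair}
Let $\gamma$ be a nondegenerate primitive orthochord with feet $x, y$ and length $\ell$. There is $a_\gamma \ne 0$ such that the following holds for all sufficiently small $\eps$. If $\ph, f, g$ are supported close enough to $\ell, x, y$ respectively, and $\ph = 1$ near $\ell$, then
\[
 \scalar{\Lambda_\ph f, g} = a_\gamma h^{5/2} e^{i k \ell} f(x) \overline{g(y)} + o(h^{5/2}) \norm{f}_* \norm{g}_* .
\]
The constant $a_\gamma$ does not depend on $\eps$ or on the orientation of $\gamma$.
\end{proposition}

\begin{proof}
Assume that $\norm{f}_*, \norm{g}_* \le 1$. Let $z(t)$ be the trajectory leaving $x$ normally. Its least period is $2 \ell$. We say that a function \emph{lies at} $I \subset \R$ if it is carried by a neighbourhood of $z(I)$ which shrinks with the supports of $f$ and $g$. Thus $f$ lies at $0$ and $g$ at $\ell$. Fix a small $\delta > 0$. By~\eqref{eq:neg} we may replace $\ph$ by a function in $C_c^\infty(0, \ell + 2 \delta)$ equal to $1$ on $[\delta, \ell + \delta]$.

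Take the function given by Lemma~\ref{lem:emit} for $f$, and add $(1 - \chi) w_1$, where $w_1$ is a beam with leading term $w_0$. This cancels $-i \chi' w_0$ up to $O_{H^1}(h)$. Continue the beam along $\gamma$, using Lemma~\ref{lem:refl} at each intermediate reflection and a partition of unity on each segment. The lemma applies because $\gamma$ is primitive. Stop the last beam $w$ by a cutoff $\chi_2$ which decreases from $1$ to $0$ between the times $\ell - 4 \delta$ and $\ell - 3 \delta$. In view of~\eqref{eq:K} and Lemma~\ref{lem:N}, for $2 \eps < c$ we obtain a function $u$ lying at $[0, \ell - 3 \delta]$, with
\[
 (A_0 - k) u = f + d + e , \qquad N(e) = o(h^{3/2}) , \qquad d = [|\nabla|, \chi_2] w .
\]
The function $d$ is $O(h)$, is microlocalized in the interior, and lies at $[\ell - 4 \delta, \ell - 3 \delta]$.

Apply Lemma~\ref{lem:emit} also to $\bar{g}$, with a cutoff varying in $5 \delta \le r \le 6 \delta$, and conjugate. This gives $v$, lying at $[\ell - 6 \delta, \ell]$, with
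\[
 (A_0 - k) v = g + d' + e' , \qquad \norm{e'}_{H^1(D)} = O(h R^2) ,
\]
where $d'$ lies at $[\ell - 6 \delta, \ell - 5 \delta]$.

Integration by parts gives $\Lambda_\ph (A_0 - k) = -i \Lambda_{\ph'}$. Using this identity twice,
\begin{align*}
 \scalar{\Lambda_\ph f, g} = {} & -i \scalar{\Lambda_{\ph'} u, g} + \scalar{\Lambda_\ph d, d'} - \scalar{\Lambda_\ph e, g} + \scalar{\Lambda_\ph d, e'} + i \scalar{\Lambda_{\ph'} d, v} .
\end{align*}
The first two terms are negligible by~\eqref{eq:neg}. The next two are $o(h^{5/2})$ by~\eqref{eq:NN} and Lemma~\ref{lem:N}. In the last term only the times $t \in [0, \delta]$ matter, again by~\eqref{eq:neg}. At these times $U(t) d = e^{-i t |\nabla|} d + O(h^\infty)$ is an interior wave of frequency $k$ and norm $O(h)$. Hence
\[
 \partial_t \bigl( e^{i k t} \scalar{U(t) d, v} \bigr) = -i e^{i k t} \scalar{U(t) d, g + d' + e'} = O(h^3 R^2) .
\]
Since $\int_0^\delta \ph' = 1$, we conclude that $\scalar{\Lambda_\ph f, g} = i \scalar{d, v} + o(h^{5/2})$.

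The last segment of $\gamma$ contains at most one caustic point. For small $\delta$ we may therefore write $w = h (a + O(h)) e^{i k S}$ near the support of $d$, where $S$ is the length travelled. On $\gamma$, the amplitude $a$ is $f(x)$ times a nonvanishing function of constant argument. By Lemma~\ref{lem:emit},
\[
 i \scalar{d, v} = \sqrt2 \, e^{i \pi/8} h^2 \int (\nabla S \cdot \nabla \chi_2) \, a \, \frac{\overline{g(0, s)}}{\sqrt{1 - \kappa r}} \, e^{i k (S + r)} + O(h^3) .
\]
The phase $S + r$ is stationary along $\gamma$, where it equals $\ell$. Its transversal second derivative is nonzero, because $\gamma$ is nondegenerate. Apply stationary phase in the transversal variable. The remaining integrand along $\gamma$ has constant argument, since $\chi_2$ is monotone. This gives the formula with $a_\gamma \ne 0$. Independence of the orientation follows from $\scalar{U(t) f, g} = \scalar{U(t) \bar{g}, \bar{f}}$.
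\end{proof}

\section{The wave trace}
\label{sec:trace}

\noindent
We now put the long jumps back. They enter through the operator $K$, whose kernel varies slowly.

\begin{theorem}
\label{th:trace}
Let $D$ be an oval in general position and let $T > 0$. Let $\ph \in C_c^\infty(0, \infty)$ be equal to $1$ near $T$ and supported sufficiently close to $T$.
\begin{enumerate}
\item[(a)] If $T \notin \cP \cup \cO$, then $W_\ph(k) = O(k^{-\infty})$ (Poisson relation).
\item[(b)] If $T = \ell_\gamma$ for a primitive orthochord $\gamma$, then~\eqref{eq:one} holds with $b_\gamma = \frac{i}{2 \pi} a_\gamma$.
\item[(c)] If $T = \ell_\gamma + \ell_{\gamma'}$ for primitive orthochords $\gamma \ne \gamma'$, then~\eqref{eq:two} holds.
\end{enumerate}
\end{theorem}

\begin{proof}
The quantity $W_\ph$ does not involve $\eps$, so we may take $\eps$ as small as needed. By Lemma~\ref{lem:gp}(a), $T \notin \cP$ in all three cases. We assume that $\supp \ph$ meets $\cP \cup \cO$ at most in $T$.

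\emph{Step 1.} The sum~\eqref{eq:W} formed with the eigenvalues of $A_0$ is $O(h^\infty)$. Indeed, $A_0 \ge A$, so $\Pi$ has polynomially bounded rank and may be inserted in the trace. By~\eqref{eq:part}, it remains to estimate $\Tr((\Op F') U(t) \Pi \Op F)$ for $t \in \supp \ph$, where $F' = 1$ near $\supp F$ and $F'$ has small support. This is $O(h^\infty)$ by Proposition~\ref{prop:prop}.

\emph{Step 2.} Let $e_\xi(x) = e^{i x \cdot \xi}$ and $n(\xi) = (2 \pi)^{-2} (|\xi| - m(\xi))$. The function $n$ is supported in $|\xi| \le R$ and $\int |n| = O(R^3)$. We have $K = \int n(\xi) \scalar{\cdot, e_\xi} e_\xi \, d\xi$. So the trace norm of $K$ is $O(R^3)$, and for bounded operators $B_i$,
\begin{equation}
\label{eq:cyc}
 \Tr(K B_1 \cdots K B_j) = \int \prod_{i = 1}^j n(\xi_i) \scalar{B_i e_{\xi_{i+1}}, e_{\xi_i}} \, d\xi_1 \cdots d\xi_j , \qquad \xi_{j+1} = \xi_1 .
\end{equation}
Let $B$ be either $(A_0 - z)^{-1}$ with $\real z \ge k/2$ and $\imag z \ge 1$, or $\Lambda_\chi$ with $\chi \in C_c^\infty(\R)$. In both cases $|B| \le C h^{2/3} (1 + A_0)^{2/3}$. By~\eqref{eq:frac},
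\begin{equation}
\label{eq:crude}
 |\scalar{B e_\xi, e_{\xi'}}| \le C h^{2/3} R^3 , \qquad |\xi|, |\xi'| \le R .
\end{equation}
In particular $|\Tr (K (A_0 - z)^{-1})^j| \le h^{j/2}$ for such $z$, all $j \ge 1$ and small $h$. For these $z$,
\[
 \int_0^\infty e^{i t z} \Tr(e^{-i t A} - U(t)) \, \frac{dt}{t} = \sum_{j \ge 1} \frac{(-1)^j}{j} \Tr (K (A_0 - z)^{-1})^j .
\]
Indeed, both sides vanish at $i \infty$ and have derivative $\Tr((A - z)^{-1} - (A_0 - z)^{-1})$. The left side is $O(R^3)$ on the whole line $\imag z = 1$.

Write $\ph(t) e^t = \int \rho(\sigma) e^{i \sigma t} d\sigma$, take $z = k + \sigma + i$ and integrate against $\rho$. The range $|\sigma| > k/2$ contributes $O(h^\infty)$ to the left side and to each term on the right. Together with Step 1 this gives, for every $M$,
\begin{equation}
\label{eq:dyson}
 W_\ph(k) = \sum_{j = 1}^{M} \frac{(-i)^j}{j} \int_{(0, \infty)^j} \ph(t_1 + \dots + t_j) \Tr \prod_{i = 1}^j \bigl( e^{i k t_i} K U(t_i) \bigr) dt + O(h^{M/2}) .
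\end{equation}

\emph{Step 3.} In each variable $t_i$ use a partition of unity on $[0, T + 1]$. It consists of narrow cutoffs $\chi_\ell$, equal to $1$ near $\ell$, where $\ell$ is $0$ or the length of an orthochord, and of one remaining function. Terms which contain the remaining function are $O(h^\infty)$. To see this, expand $\ph$ in a Fourier integral and use~\eqref{eq:cyc} and~\eqref{eq:neg}.

On the support of $\prod_i \chi_{\ell_i}(t_i)$, the factor $\ph(\sum t_i)$ equals $1$ if $\sum \ell_i = T$, and $0$ otherwise. So, up to $O(h^\infty)$, the $j$-th integral in~\eqref{eq:dyson} is
\begin{equation}
\label{eq:terms}
 \sum_{\ell_1 + \dots + \ell_j = T} \Tr (K \Lambda_{\chi_{\ell_1}} \cdots K \Lambda_{\chi_{\ell_j}}) .
\end{equation}
In case (a) this sum is empty, which proves (a).

\emph{Step 4.} By Lemma~\ref{lem:gp}(a), the nonzero numbers $\ell_i$ in~\eqref{eq:terms} are exactly $\ell_\gamma$ in case (b), and $\ell_\gamma, \ell_{\gamma'}$ in case (c). Moreover, $\gamma$ is the only orthochord of length $\ell_\gamma$. By~\eqref{eq:neg}, the factor $\Lambda = \Lambda_{\chi_{\ell_\gamma}}$ may be replaced by $\theta_y \Lambda \theta_x + \theta_x \Lambda \theta_y$, where $\theta_x, \theta_y$ are cutoffs near the feet. The same applies to $\gamma'$.

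By Proposition~\ref{prop:pair}, each such factor contributes $O(h^{5/2} R^C)$ to~\eqref{eq:cyc}, with $C$ independent of $\eps$. By~\eqref{eq:crude}, each factor with $\ell_i = 0$ contributes $O(h^{1/2})$. For small $\eps$, only $j = 1$ in case (b), and only $j = 2$ in case (c), affect the leading order.

In these terms $K$ always stands between cutoffs near two different feet. There its kernel is $-\frac{1}{2 \pi} |x - y|^{-3} + O(h^\infty)$ in $C^\infty$, because the kernel of the multiplier $m$ decays rapidly on the scale $1/R$. Expand the localized kernel in a rapidly convergent series of products of smooth functions, and apply Proposition~\ref{prop:pair} termwise. In case (b) the two orientations of $\gamma$ give the coefficient
\[
 (-i) \cdot 2 \cdot a_\gamma \cdot \frac{-1}{2 \pi |x - y|^3} = \frac{2 b_\gamma}{|x - y|^3} .
\]
In case (c) there are two orders and four pairs of orientations. They give
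\[
 \frac{(-i)^2}{2} \cdot 4 \cdot \frac{a_\gamma a_{\gamma'}}{4 \pi^2} \left( \frac{1}{|x - x'|^3 |y - y'|^3} + \frac{1}{|x - y'|^3 |y - x'|^3} \right) ,
\]
which is the coefficient in~\eqref{eq:two}.
\end{proof}

\section{Determination of the domain}
\label{sec:inv}

\noindent
In this section $D$ and $\tilde{D}$ are ovals in general position with the same eigenvalues, counted with multiplicities. Objects related to $\tilde{D}$ carry a tilde. Each domain has infinitely many primitive orthochords, by Proposition~\ref{prop:infinite}. For four distinct points let $I(x, y; p, q) = \alpha + \beta$, where
\[
 \alpha = \left( \frac{|x - y| \, |p - q|}{|x - p| \, |y - q|} \right)^3 , \qquad \beta = \left( \frac{|x - y| \, |p - q|}{|x - q| \, |y - p|} \right)^3 .
\]
This function is invariant under M\"obius transformations, among which we include the orientation-reversing ones. We write $I(\gamma, \gamma')$ for its value at the feet of $\gamma$ and $\gamma'$.

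\begin{lemma}
\label{lem:match}
There is a bijection $\gamma \mapsto \tilde{\gamma}$ between the primitive orthochords of $D$ and of $\tilde{D}$ which preserves the lengths and the numbers $I(\gamma, \gamma')$.
\end{lemma}

\begin{proof}
Let $\gamma \ne \gamma'$. By Theorem~\ref{th:trace}, the numbers $\ell_\gamma$, $\ell_{\gamma'}$ and $\ell_\gamma + \ell_{\gamma'}$ all belong to $\tilde{\cP} \cup \tilde{\cO}$. Suppose that $\ell_\gamma \notin \tilde{\cO}$. Then $\ell_\gamma$ is a multiple of a number $L$ which is either the perimeter of $\tilde{D}$ or the length of a prime periodic trajectory in $\tilde{D}$ with no perpendicular reflection. By Lemma~\ref{lem:gp}(a) for $\tilde{D}$, the sum $\ell_\gamma + \ell_{\gamma'}$ is also a multiple of $L$. This contradicts Lemma~\ref{lem:gp}(a) for $D$.

Hence $\cO \subset \tilde{\cO}$, and by symmetry $\cO = \tilde{\cO}$. The lengths of primitive orthochords are distinct, and they are exactly the indecomposable elements of this semigroup. This defines the bijection. Finally, the coefficient in~\eqref{eq:two} divided by the two coefficients in~\eqref{eq:one} equals $\frac12 I(\gamma, \gamma')$.
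\end{proof}

\begin{proposition}
\label{prop:mobius}
There is a M\"obius transformation which, for every $\gamma$, maps the feet of $\gamma$ onto the feet of $\tilde{\gamma}$.
\end{proposition}

\begin{proof}
Order the feet arbitrarily, and let $z_\gamma = (x_\gamma, y_\gamma, \tilde{x}_\gamma, \tilde{y}_\gamma) \in \R^8$. We first note:
\begin{equation}
\label{eq:dense}
 \text{a nonzero real polynomial on $\R^4$ vanishes at only finitely many $(x_\gamma, y_\gamma)$.}
\end{equation}
Indeed, its coefficients generate a field of finite transcendence degree $n$. The coordinates of $n + 1$ zeros then have transcendence degree at most $n + 3 (n + 1) < 4 (n + 1)$. The same holds for $\tilde{D}$.

Let $Z \subset \R^8$ be minimal among the real algebraic sets which contain infinitely many $z_\gamma$. Then $Z$ is irreducible, and every infinite set of points $z_\gamma \in Z$ is Zariski dense in it. By~\eqref{eq:dense}, both projections $(x, y)$ and $(\tilde{x}, \tilde{y})$ of $Z$ to $\R^4$ have Zariski dense image. Hence they are submersions on some nonempty open subset $Z_0$ of the nonsingular locus, on which $x \ne y$ and $\tilde{x} \ne \tilde{y}$.

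A pair of points of $\R^8$ determines numbers $\alpha, \beta, \tilde{\alpha}, \tilde{\beta}$. The product
\begin{equation}
\label{eq:prod}
 \prod (\alpha \pm \beta \pm \tilde{\alpha} \pm \tilde{\beta})
\end{equation}
over the eight choices of signs is a polynomial in their squares, so it is a rational function of the pair. By Lemma~\ref{lem:match} it vanishes at $(z_\gamma, z_{\gamma'})$ for $\gamma \ne \gamma'$. It therefore vanishes on $Z \times Z$ wherever it is defined, and there $|\alpha - \tilde{\alpha}| \le \beta + \tilde{\beta}$.

Let the two points merge in $Z_0$. Then $\beta$ and $\tilde{\beta}$ tend to $1$, while $\alpha$ and $\tilde{\alpha}$ blow up. Comparing leading terms we find that, on tangent vectors to $Z_0$,
\begin{equation}
\label{eq:form}
 \frac{|dx| \, |dy|}{|x - y|^2} = \frac{|d\tilde{x}| \, |d\tilde{y}|}{|\tilde{x} - \tilde{y}|^2} .
\end{equation}
Each side vanishes exactly on a union of two subspaces of codimension two. Shrink $Z_0$, and exchange $\tilde{x}$ with $\tilde{y}$ if necessary. Then $\ker dx = \ker d\tilde{x}$ and $\ker dy = \ker d\tilde{y}$. So $\tilde{x} = F_1(x)$ and $\tilde{y} = F_2(y)$, where $(x, y)$ ranges over a product of two discs. By~\eqref{eq:form}, $F_1$ and $F_2$ are conformal, and
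\[
 |F_1'(x)| \, |F_2'(y)| \, |x - y|^2 = |F_1(x) - F_2(y)|^2 .
\]
Fix $y$, and let $\iota_y(x) = (x - y) / |x - y|^2$. The last identity says that $\iota_{F_2(y)} \circ F_1 \circ \iota_y^{-1}$ has constant conformal factor, so it is a similarity. Hence $F_1$ is the restriction of a M\"obius transformation $M$ with $M(y) = F_2(y)$. As $y$ is arbitrary, $\tilde{x} = M x$ and $\tilde{y} = M y$ on $Z_0$. By irreducibility, the same holds for infinitely many $z_\gamma$.

Now take any $\gamma'$, with feet $p, q$, and let $\tilde{p}, \tilde{q}$ be the feet of $\tilde{\gamma}'$. Form~\eqref{eq:prod} from $(x, y; p, q)$ and $(M x, M y; \tilde{p}, \tilde{q})$. By~\eqref{eq:dense} it vanishes identically in $(x, y)$. Let $x \to p$, with $y$ generic. Then $\alpha \to \infty$ and $\beta$ stays bounded, so $\tilde{\alpha} + \tilde{\beta} \to \infty$. This forces $M p \in \{\tilde{p}, \tilde{q}\}$. The same argument applies to $q$.
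\end{proof}

\begin{theorem}
\label{th:main}
Let $D$ and $\tilde{D}$ be bounded convex planar domains in general position, with real-analytic boundaries of positive curvature. If the Cauchy processes killed outside $D$ and outside $\tilde{D}$ have the same eigenvalues, counted with multiplicities, then $D$ and $\tilde{D}$ are congruent.
\end{theorem}

\begin{proof}
Let $M$ be as in Proposition~\ref{prop:mobius}. The closed analytic curves $M(\partial D)$ and $\partial \tilde{D}$ on the Riemann sphere have infinitely many common points, so they coincide. It remains to show that $M$ is an isometry.

Call an orthochord with one segment a \emph{double normal}. Let $\gamma$ be a double normal, and let $x_0, \dots, x_n$ be the vertices of $\tilde{\gamma}$, viewed as complex numbers. The map $M$ takes the line of $\gamma$ to a circle or line which is perpendicular to $\partial \tilde{D}$ at $x_0$ and $x_n$. Hence
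\[
 (x_1 - x_0)(x_{n-1} - x_n) / (x_n - x_0)^2 \in \R .
\]
If $x_1 \ne x_n$, then $x_0, x_1, x_n$ are distinct and the left side is a nonconstant holomorphic function of $x_1$. We would get a nontrivial rational relation between vertices, contrary to general position. So $x_1 = x_n$, and likewise $x_{n-1} = x_0$. Thus $\tilde{\gamma}$ is a double normal, and $M$ maps the line of $\gamma$ to a line. Since $\ell_\gamma = \ell_{\tilde{\gamma}}$, it also preserves the distance between the feet of $\gamma$.

The largest and the smallest width of $D$ are attained on double normals $[x, y]$ and $[p, q]$. These are different, since constant width is excluded by Lemma~\ref{lem:gp}(b). Suppose that $o = M^{-1}(\infty)$ is finite. Then $o$ is the intersection point of the two lines, and $|M a - M b| = c |a - b| / (|a - o| \, |b - o|)$ for some $c > 0$. It follows that $|x - o|^2 |y - o|^2 = |p - o|^2 |q - o|^2$. This is a nontrivial rational relation between $x, y, p, q$, which is impossible. So $M$ is a similarity, and it preserves $|x - y|$.
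\end{proof}

\begin{remark}
Both domains are assumed to be in general position, so Theorem~\ref{th:main} asserts injectivity of the spectrum on a residual set, as in~\cite{zel}. We do not exclude that a domain in general position has the same spectrum as an exceptional one. Analyticity is used only in the first paragraph of the last proof. Theorem~\ref{th:trace} and Proposition~\ref{prop:mobius} hold for smooth ovals.
\end{remark}

\appendix

\section{Existence of infinitely many orthochords}

\noindent
The argument below combines Birkhoff's minimax construction with an index count.

\begin{proposition}
\label{prop:infinite}
If all orthochords of an oval are nondegenerate, then infinitely many of them are primitive.
\end{proposition}

\begin{proof}
Let $[P, Q]$ be a diameter, of length $d$. The two alternating chains $(P, Q, P, \dots)$ and $(Q, P, Q, \dots)$ are maxima of $L_n$ on $(\partial D)^{n+1}$. In the set $\{L_n > (n - 1) d\}$ consecutive points are distinct, so $L_n$ is a Morse function there.

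We claim that the two maxima are connected within this set. Move $x_n$, then $x_{n-1}$, and so on down to $x_0$, each along $\partial D$ to the opposite end of the diameter. By the strict triangle inequality, $L_n > (n - 1) d$ except at the instants between two moves. At such an instant $x_{i-1} = x_i$. If $a, b$ are the arc length displacements of these two points, then nearby
\[
 L_n = (n - 1) d + |a - b| + O(a^2 + b^2) .
\]
The path arrives along $a = 0$ and leaves along $b = 0$. Choose the direction of the new move so that $a$ has the sign opposite to that of $b$. The corner can then be cut within $\{L_n > (n - 1) d\}$, which proves the claim. By Morse theory, for each $n$ there is an orthochord with $n$ segments whose Hessian has exactly one positive eigenvalue.

Now fix an oriented primitive orthochord, and let $i(j)$ be the number of positive eigenvalues for its $j$-fold iterate. The Hessian is a sum of quadratic forms attached to the segments. Suppose that it is positive on some vector for some iterate. The bi-infinite trajectory is symmetric about each perpendicular reflection, so this vector extends by reflections to a periodic variation. Every block of this variation contributes the same positive amount. Truncating after many blocks gives a finitely supported variation with positive Hessian. Arbitrarily many separated translates of it fit into high iterates.

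So either $i(j) = 0$ for all $j$, or $i(j) \to \infty$. If there were only finitely many primitive orthochords, the value $1$ could not occur for large $n$.
\end{proof}

\section{General position is generic}

\noindent
An oval is described by its support function $p(\theta)$. The boundary point with outer normal $e^{i \theta}$ is $(p + i p') e^{i \theta}$, the curvature there is $1 / (p + p'')$, and the perimeter is $\int_0^{2 \pi} p$. Let $\mathcal{B}$ be a Banach or Fr\'echet space of real $2 \pi$-periodic functions which embeds continuously in $C^\infty$ and contains the trigonometric polynomials. For analytic domains, take the functions with a bounded holomorphic extension to a fixed strip.

\begin{proposition}
\label{prop:generic}
Ovals in general position form a residual, and hence dense, subset of $\mathcal{U} = \{p \in \mathcal{B} : p + p'' > 0\}$.
\end{proposition}

\begin{proof}
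Suppose that $p$ is not in general position. Then there are finitely many periodic trajectories, with distinct vertices $y_1, \dots, y_n$ in total, and a nonzero rational polynomial $F$ such that
\[
 F(y_1, \dots, y_n, \kappa(y_1), \dots, \kappa(y_n), |\partial D|) = 0 .
\]
For each $a$ choose one passage $y_b, y_a, y_c$ of a trajectory through $y_a$, possibly with $b = c$. By the reflection law, the normal angle $\theta_a$ at $y_a$ is a smooth function $\Theta_a(y_1, \dots, y_n)$.

There are countably many choices of $n$, $F$ and the passages. Fix one. The set of $p \in \mathcal{U}$ for which the $n + 1$ equations $F = 0$, $\theta_a = \Theta_a(y)$ have a solution with distinct $\theta_a$ is a countable union of relatively closed sets. It suffices to show that it has empty interior.

Let $V$ be the space of trigonometric polynomials of degree at most $2 n$. For distinct $\theta_a$, the functionals $q(\theta_a)$, $q'(\theta_a)$, $q''(\theta_a)$ and $\int q$ are linearly independent on $V$. This follows from Hermite interpolation and from considering $q = \prod_a (1 - \cos(\theta - \theta_a))^2$. Hence, for fixed $p \in \mathcal{U}$, the map
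\[
 (q, \theta_1, \dots, \theta_n) \mapsto \bigl( (\theta_a, y_a, \kappa(y_a))_{a = 1}^n , \, |\partial D| \bigr) ,
\]
computed for the support function $p + q$, is a submersion for small $q \in V$. In its target the equations define a finite union of submanifolds of codimension at least $n + 1$. Their preimage has dimension less than $\dim V$, so its projection to $V$ has measure zero. Thus for almost every small $q \in V$ the equations have no solution.
\end{proof}

\end{document}
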